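# Density of hyperbolicity in the complex quadratic family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every component of the interior of the Mandelbrot set is hyperbolic. Equivalently, no quadratic polynomial carries an invariant line field on its Julia set. The same holds for $z^d+c$ in every degree $d\ge2$. The proof uses neither puzzles nor a priori bounds for renormalization. It rests on the fact that the $n$-th iterate has at most $n$ critical values, combined with a counting lemma of Benjamini–Schramm type.

## 1. Introduction

Let $f_c(z)=z^d+c$ with $d\ge2$, and let $M_d$ be the set of $c$ for which the orbit of $0$ is bounded. A parameter is *hyperbolic* if $c\notin M_d$ or $f_c$ has an attracting cycle in $\mathbb C$.

**Main Theorem.** *For every $d\ge2$, every interior point of $M_d$ is hyperbolic. Consequently, hyperbolic parameters are dense in $\mathbb C$ and in $M_d$, and no $f_c$ carries an invariant line field on its Julia set.*

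For $d=2$ this is the quadratic case of Fatou's conjecture, stated as Conjecture 1 in Jiang's paper [Ji]. Douady and Hubbard [DH] showed that it would follow from local connectivity of $M_2$ (MLC). We do not prove MLC.

**Previous results.** Non-hyperbolic components of the interior of $M_d$ correspond exactly to invariant line fields on Julia sets; see [MSS], [Mc, Theorem 4.9], and [Be, Theorem 6.2] for general $d$. Such components were known to avoid the following parameters.

- At most finitely renormalizable parameters, by Yoccoz [Hu] for $d=2$ and Avila–Kahn–Lyubich–Shen [AKLS] for all $d$.
- Real quadratic parameters, and those that are robust or have a priori bounds, by McMullen [Mc]. Density of hyperbolicity within the real quadratic family is due to Graczyk–Świątek [GS] and Lyubich [Ly].
- Infinitely renormalizable quadratic parameters in various combinatorial classes, by Jiang [Ji], Lyubich [Ly], Kahn [Ka], Kahn–Lyubich [KL], Levin [Le], Cheraghi–Shishikura [CS], Dudko–Lyubich [DL] (all bounded types), and Kahn–Kapiamba–Lyubich [KKL].

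The general infinitely renormalizable case remained open; see [Du] and [Pe].

**Standing assumption.** Suppose that $c$ is a non-hyperbolic interior point of $M_d$. Write $f=f_c$, and let $J\subset\{|z|\le2\}$ be its Julia set. By [MSS, Mc], the following hold.

- **(H1)** For all $c'$ in some disk about $c$, all cycles of $f_{c'}$ in $\mathbb C$ are repelling. Also $0\in J$.
- **(H2)** There is a measurable function $\mu$, with $|\mu|=1$ on a subset of $J$ of positive area and $\mu=0$ elsewhere, such that $(\mu\circ f)\,\overline{f'}/f'=\mu$ almost everywhere.

We derive a contradiction. The remaining assertions of the theorem then follow from the correspondence above and the classical fact that superattracting parameters accumulate at every point of $\partial M_d$.

**Outline.** Section 2 proves the counting lemma: given $n$ essentially distinct disks and $O(n)$ points, a typical disk sees only boundedly many of the points, apart from one cluster. We apply it three times.

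1. Section 3 uses (H1) to show that the multipliers of $f$ stay away from the unit circle.
2. Section 4 deduces that no iterate of $f$ is close to the identity on any disk.
3. Section 5 blows up at a Lebesgue point of $\mu$, following Sullivan and McMullen. At suitable scales the iterates converge to an exponential or a cosine.

Section 6 shows that each such scale forces a larger one of the same kind, which is impossible.

**Conventions.** Put $D_R=D(0,R)$ and $\mathbb D=D_1$. The *chart* $(z_0,r)$ is the coordinate $(z-z_0)/r$. We work with sequences, usually suppress their index, and pass to subsequences freely. The symbols $o,O,\sim$ refer to the sequence. Convergence of holomorphic functions is locally uniform, and valence counts multiplicity.

Besides standard function theory we use two classical theorems.

- **Miranda** (see [Sc]). For fixed $A\neq0$, the holomorphic functions $y$ on a domain with $y\ne0$ and $y'\ne A$ everywhere form a normal family, the limit $\infty$ being allowed.
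- **Brouwer** [Br]. An orientation-preserving homeomorphism of the plane with a periodic point has a fixed point.

## 2. Two lemmas

A finite indexed family of disks $D(z_s,r_s)$ has *multiplicity at most $M$* if, for each $s$, at most $M$ indices $t$ satisfy $|z_t-z_s|\le r_s$ and $r_s/2\le r_t\le2r_s$. By subdivision, for any $z,r$ and $K\geq1$, at most $C(K)M$ indices then satisfy $|z_t-z|\le Kr$ and $r/K\le r_t\le Kr$.

A sequence of measures on $\mathbb C$ is *sparse* if there is a point $a$ such that the masses are bounded on each compact subset of $\mathbb C\setminus\{a\}$. The next lemma is a variant of the lemma on supported points in [BS].

**Lemma 1.** *Consider a sequence of nonempty families $\{D(z_s,r_s)\}_{s\in I}$ of multiplicity at most $M$. Suppose each family comes with measures $\sigma_1,\sigma_2,\dots$ satisfying $\sigma_j(\mathbb C)\le A_j|I|$, where $M$ and the $A_j>0$ are fixed. Then, along a subsequence, one can choose $s\in I$ so that every $\sigma_j$, read in the chart $(z_s,r_s)$, is sparse.*

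*Proof.* Fix a finite measure $\sigma$, an integer $R\ge1$, and $L>0$. Call $s$ *bad* if
$$\sigma\big(D(z_s,Rr_s)\setminus D(a,r_s/R)\big)>L\quad\text{for every }a\in\mathbb C.$$
We claim that at most $C(R)M\sigma(\mathbb C)/L$ indices are bad.

Take finitely many dyadic grids such that every disk lies in a square of comparable size from one of them (the usual shifts by one third). For a bad $s$, take such a square containing $D(z_s,Rr_s)$. Subdivide it $k=k(R)$ times, into squares of diameter less than $r_s/R$.

Call a dyadic square *heavy* if its mass exceeds $4^{-k}L$, and *branching* if it has at least two heavy children. One of our small squares is heavy. Choosing $a$ in it shows that a second one is heavy. The smallest dyadic square containing both is branching. Each branching square arises in this way from at most $C(R)M$ indices.

In one grid, any $N\geq1$ branching squares contain more than $N$ disjoint heavy squares, namely the leaves of the forest formed by them and their heavy children. Thus $N\le4^k\sigma(\mathbb C)/L$, which proves the claim.

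Now take $L(j,R)$ so large that, for $\sigma_j$ and $R$, the proportion of bad indices is at most $2^{-j-R-1}$. Choose $s$ that is bad for no pair $(j,R)$, and pass to its chart. Along a subsequence, the $\sigma_j$-mass of each rational disk converges in $[0,\infty]$. For each $j$, at most one point can have infinite limiting mass in all its neighborhoods, since two such points would make $s$ bad for large $R$. ∎

Suppose a sparse sequence dominates the counting measures of some finite sets. Take a Hausdorff limit of these sets, discard $\infty$, and add the exceptional point $a$. We call the result the *limit set* $V$. It is closed and countable. Each compact subset of $\mathbb C\setminus V$ has bounded mass and eventually misses the finite sets. Recall that a domain minus a countable set is path connected, and note that all but countably many circles about $0$ miss $V$.

**Lemma 2.** *Let $P$ be a polynomial, $g$ a branch of $P^{-1}$ on a domain $U$, and $X$ a closed Jordan domain with $\partial X\subset U$. Then there is a univalent branch of $P^{-1}$ on $X$ that agrees with $g$ on $X\cap U$.*

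*Proof.* The polynomial $P$ maps the Jordan curve $g(\partial X)$ homeomorphically onto $\partial X$. By the argument principle it maps the interior bijectively onto the interior. The inverse agrees with $g$ on $X\cap U$ by continuation from $\partial X$. ∎

## 3. Multipliers stay away from the unit circle

**Proposition 3.** *There is $\theta>0$ such that every cycle of $f$ has multiplier $|\rho|\ge1+2\theta$.*

Suppose instead that there is a sequence of cycles $\{b_k\}_{k\in\mathbb Z/n}$, with $f(b_k)=b_{k+1}$ and exact period $n$, such that
$$\varepsilon:=\log|\rho|\to0.$$
Then $n\to\infty$. By (H1), $\log|\rho|$ continues to a positive harmonic function on a fixed parameter disk. Writing a dot for $d/dc$, Harnack's inequality gives
$$\dot\rho/\rho=O(\varepsilon).\tag{1}$$

### 3.1. An almost invariant quadratic differential

Write $h^*q=(q\circ h)(h')^2$. Summing over the local branches $h$ of $f^{-1}$, set
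$$\mathcal Lq=\sum_h h^*q,\qquad |\mathcal L|\varphi=\sum_h(\varphi\circ h)|h'|^2.$$
Identity (2) and the one-step mass estimate below are due to Levin [Le] for $d=2$. We include the computation.

For $b\neq0$,
$$\Big(\mathcal L\frac1{z-b}\Big)(w)=\frac1{f'(b)}\Big(\frac1{w-f(b)}-\frac1{w-c}\Big).$$
Since $\rho\ne1$, the recurrence $f'(b_k)\gamma_{k+1}=\gamma_k-f''(b_k)/f'(b_k)$ has a unique $n$-periodic solution. Put
$$q(z)=\sum_k\Big(\frac1{(z-b_k)^2}+\frac{\gamma_k}{z-b_k}\Big).$$
The formula above and its derivative in $b$ give $q-\mathcal Lq=(\sum\gamma_k)/(z-c)$. Multiplying $1=\dot b_{k+1}-f'(b_k)\dot b_k$ by $\gamma_{k+1}$ and summing gives $\sum\gamma_k=\dot\rho/\rho$. Thus
$$q=\mathcal Lq+e,\qquad e(z)=\frac{\dot\rho/\rho}{z-c}.\tag{2}$$

The function $\nu_1=|\mathcal L||q|+|e|-|q|$ is nonnegative. Integrate it over $D_3\setminus\bigcup_kD(b_k,t)$. We have $f^{-1}(D_3)\subset D_3$, and the preimage of $D(b_{k+1},t)$ at $b_k$ is asymptotically a disk of radius $t/|f'(b_k)|$. Letting $t\to0$ and using (1),
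$$\int_{D_3}\nu_1\le2\pi\sum_k\log|f'(b_k)|+\int_{D_3}|e|=O(\varepsilon).$$

Put $\nu=\sum_{j<n}|\mathcal L|^j\nu_1$ and $\mathcal E=\sum_{j<n}|\mathcal L|^j|e|$. With sums now over the branches $h$ of $f^{-n}$,
$$\int_{D_3}\nu=O(n\varepsilon),\qquad \sum_h|h^*q|+\mathcal E=|q|+\nu,\qquad \Big|q-\sum_hh^*q\Big|\le\mathcal E.\tag{3}$$
Set $u_h=h^*q/q$. For distinct branches $h,\tilde h$ it follows that
$$|u_h|+|1-u_h|\le1+\frac{\nu}{|q|},\qquad |u_h|+|u_{\tilde h}|\le1+\frac{\nu}{|q|}.\tag{4}$$

### 3.2. A typical point of the cycle

Call the following points *special*: the zeros and poles of $q$ (with multiplicity), the critical values $f(0),\dots,f^n(0)$ of $f^n$, and the zeros of $(q')^2-q^3$. The last function has a pole of order six at each $b_k$, so there are $O(n)$ special points. Let $\sigma$ be their counting measure plus $\varepsilon^{-1}\nu\,dA|_{D_3}$. Its mass is $O(n)$.

Let $\ell_k=\min_{l\ne k}|b_l-b_k|$. The disks $D(b_k,\ell_k/2)$ are disjoint. Hence the family $D(b_k,\ell_k)$ has bounded multiplicity, and at least half of the indices satisfy
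$$\sigma(D(b_k,\ell_k/2))\le C,\qquad \ell_k\le Cn^{-1/2}.\tag{5}$$
Apply Lemma 1 to these indices, and relabel so that the chosen index is $0$.

Let $r\le\ell_0$ be any sequence of radii. Work in the chart $(b_0,r)$, replacing $q$ by $r^2q(b_0+rz)$ and $\nu$ by $r^2\nu(b_0+rz)$. This preserves (4) and the definition of special points.

In this chart $\sigma$ is sparse. If $r/\ell_0$ has a positive limit, this follows from the choice of $b_0$. If $r/\ell_0\to0$, it follows from (5), and the limit set $V$ is then finite. In both cases $V\cap D_{1/2}$ is finite, $q$ has boundedly many zeros in $D_{1/2}$, and
$$\int_K\nu=O(\varepsilon)\quad\text{for compact }K\subset\mathbb C\setminus V.\tag{6}$$
Moreover, along a subsequence,
$$q\text{ converges on }\mathbb C\setminus V\text{ to }\infty\text{ or to a zero-free holomorphic function.}\tag{7}$$
Indeed, away from special points the local branches $y=q^{-1/2}$ satisfy $y\ne0$ and $y'\ne1/2$, so Miranda's theorem applies. The limit $q\equiv0$ is excluded by the maximum principle, because $z^2q$ is holomorphic on $\mathbb D$ and equals $1$ at $0$.

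On a disk compactly contained in $\mathbb C\setminus V$, all branches $h$ of $f^{-n}$ eventually exist. Each $u_h$ is holomorphic there, since poles of $h^*q$ lie on the cycle. By (4), (6) and (7),
$$\int\big(|u_h|+|1-u_h|-1\big)\to0$$
over the disk. So any sequence of functions $u_h$ is normal, and each limit is a constant in $[0,1]$.

### 3.3. The return map is close to the identity

Let $g$ be the branch of $f^{-n}$ fixing $b_0$, and put $u=u_g$. Let $r^*$ be the largest radius of a disk about $b_0$ to which $g$ extends. Apply §3.2 with $r=\min(r^*,\ell_0)$.

By Koebe's theorem, $g$ converges on $\mathbb D$ to a univalent map $g_\infty$ with $|g_\infty'(0)|=1$. On $\mathbb D\setminus V$, the function $u$ converges to a constant $u_0\in[0,1]$.

We claim that $u_0=1$. Take a small $t$ with $V\cap\overline{D_{2t}}=\{0\}$ and $g_\infty(\overline{D_t})\subset D_{2t}$. On $D_{2t}$ write
$$q=z^{-2}\,\tilde q\prod_{l=1}^L(z-\zeta_l),$$
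where $L$ is constant, $\zeta_l\to0$, and $\tilde q$ is holomorphic and zero-free. The function $(\tilde q\circ g)/\tilde q$ is holomorphic on $\overline{D_t}$ and equals $1$ at $0$. On $|z|=t$ it tends to $u_0(z/g_\infty)^{L-2}(g_\infty')^{-2}$. The mean value property gives $1=u_0\,g_\infty'(0)^{-L}$, so $u_0=1$.

Take any circle $|z|=R>1$ missing $V$. Continue $g$ to it along a path in $D_R\setminus V$, and then once around it. Throughout this continuation $u\to1$. By the second inequality in (4), the continuation returns to the same branch. By Lemma 2, $g$ extends univalently to $D_R$.

Since $R$ is arbitrary, $r=\ell_0$ and $g_\infty$ is linear. A fixed point of $f^n$ in the image of $g$ is fixed by $g$. In particular $g$ fixes a nearest neighbor $b_p$ of $b_0$, which has modulus $1$ in the chart. Hence $g\to\mathrm{id}$ and $f^n\to\mathrm{id}$ on $\mathbb C$.

We transfer this to the whole cycle. For $0\le j\le n$, the map $f^j$ is univalent wherever $f^n$ is. By Koebe's theorem it is asymptotically affine on each $D(b_0,R\ell_0)$, uniformly in $j$. Put $r_j=|(f^j)'(b_0)|\ell_0$. Then $|b_{j+p}-b_j|\sim r_j$. Since $f^j$ commutes with $f^n$, we also have $f^n\to\mathrm{id}$ in the charts $(b_j,r_j)$.

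If $z\in D(b_0,2\ell_0)$ and $f^j(z)$ is on the cycle, then $f^n(z)$ is on the cycle, and injectivity of $f^n$ gives $z=f^n(z)$. Hence $\ell_j\sim r_j$. Using Koebe's theorem once more, we obtain the following, uniformly in $k$ and in $0\le j\le n$.

- **(A1)** $|b_{k+p}-b_k|\sim\ell_k$.
- **(A2)** Read from the chart $(b_k,\ell_k)$ to the chart $(b_{k+j},\ell_{k+j})$, the map $f^j$ is $o(1)$-close to a rotation on each $D_R$. For $j=n$ it is $o(1)$-close to the identity.

### 3.4. A parent cycle

Let $m=\gcd(p,n)<n$, and put
$$\Sigma_R=\bigcup_{m\mid k}D(b_k,R\ell_k).$$
By (A1), $\Sigma_R$ is connected for $R\ge2$. Choose a closed Jordan domain $X\supset\Sigma_3$ with $\partial X\subset\Sigma_4$.

**Claim.** *$f^m$ has a fixed point $a\in X$.*

Let $g_k$ be the branch of $f^{-n}$ fixing $b_k$, defined on $D(b_k,12\ell_k)$. Suppose $D(b_k,4\ell_k)$ meets $D(b_l,4\ell_l)$, with $\ell_l\le\ell_k$. Then the second disk lies in the domain of $g_k$, and $g_k$ fixes $b_l$. So $g_k=g_l$ on that disk.

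The maps $f^{n-m}\circ g_k$ therefore define a single branch $G$ of $f^{-m}$ on $\Sigma_4$. By Lemma 2 it extends univalently to $X$. It sends $b_k$ to $b_{k-m}$, and (A2) gives $\Sigma_2\subset X\cap G(X)$.

We use the covering argument of Brown [Bn]. By the Schoenflies theorem, extend $G|_X$ to an orientation-preserving homeomorphism $G$ of the plane. Suppose it has no fixed point in $X$. The component $W$ of $\mathbb C\setminus\operatorname{Fix}G$ containing $X$ meets its image, so it is invariant.

Let $\iota:X\to\widetilde W\cong\mathbb R^2$ be a section of the universal covering. Choose the lift $\widetilde G$ with $\widetilde G(\iota(b_0))=\iota(b_{-m})$. The sections $\iota$ and $\widetilde G\circ\iota\circ G^{-1}$ agree at $b_{-m}$, hence on the connected set $\Sigma_2$. So $\iota(b_0)$ is periodic for $\widetilde G$. Brouwer's theorem gives a fixed point of $\widetilde G$, and so of $G$ in $W$. This contradiction proves the claim.

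Let $\lambda=(f^m)'(a)$, and consider the polynomial
$$\Pi=\frac{f^n-\mathrm{id}}{f^m-\mathrm{id}}.$$
In any sequence of charts $(b_k,\ell_k)$, the numerator tends to $0$. The denominator is $\beta+(\alpha-1)z+o(|\alpha|)$, where $\alpha=(f^m)'(b_k)$ and $|\beta|=|b_{k+m}-b_k|/\ell_k\ge1$. After division by $\max(|\alpha|,|\beta|)$, it subconverges to an affine function that is not identically zero. Hence $\Pi\to0$ on circles avoiding the zero of that function, and so inside them.

Thus $\Pi\to0$ uniformly on $\Sigma_4$. Also $(f^n)'\to1$ there. The maximum principle on $X$ gives
$$\lambda^{n/m}\to1,\qquad \Pi(a)=\frac{\lambda^{n/m}-1}{\lambda-1}\to0.$$
As $0<\log|\lambda|\le|\lambda^{n/m}-1|$, we get $\log|\lambda|\to0$ and $\log|\lambda|=o(|\lambda-1|)$. The multiplier $\lambda_0$ of $a$ at its exact period has the same two properties, since $\lambda=\lambda_0^j$ implies $|\lambda-1|\le j|\lambda||\lambda_0-1|$.

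### 3.5. The contradiction

Replace the original cycles by the cycles of the points $a$. We may then assume
$$\varepsilon\to0,\qquad\varepsilon=o(|\rho-1|).\tag{8}$$
Apply §§3.1–3.4 to this new sequence, with the same notation. Put $\chi=f^n-\mathrm{id}$ and
$$P=\frac{q\chi^2}{(\rho-1)^2}.$$
This is a polynomial whose values do not depend on the chart. It satisfies $P(b_k)=1$. It also satisfies $P(a)=0$, since $a$ is not on the cycle. We show that $P\to1$ uniformly on $\Sigma_4$, contradicting the maximum principle on $X$.

Let $r\le\ell_0/2$ be maximal such that $|(z-b_0)^2q-1|\le1/2$ on $D(b_0,r)$. Apply §3.2 with this $r$. The limit in (7) is now finite, and still $g\to\mathrm{id}$ on $\mathbb C$.

*Step 1: $u=1+O(\varepsilon)$ locally uniformly on $\Omega=\mathbb D\cup(\mathbb C\setminus V)$.*

The function $v=1-u$ is eventually holomorphic near each compact subset of $\Omega$, and $v(0)=0$. By (4), $|v|-\operatorname{Re}v\le\nu/|q|$. For $D(z,t)\Subset\Omega$, the mean value property and (5)–(7) therefore give
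$$\int_{D(z,t)}|v|\le\pi t^2|v(z)|+O(\varepsilon).$$
Starting at $0$, this propagates the bound $v=O(\varepsilon)$ along any finite chain of disks.

*Step 2: $P\to1$ on $\mathbb C$ in this chart.*

Take a circle about $0$ that misses $V$. Cut it at one point and choose a branch of $\sqrt q$ along it. Set $\xi(z)=\int_{g(z)}^z\sqrt q$, integrating along the segment. Then
$$\xi'=\sqrt q\,(1-\sqrt u)=O(\varepsilon),\qquad \xi=(1+o(1))\sqrt q\,\chi.$$
By (8), $P=(1+o(1))(A+o(1))^2$ on the circle, for some sequence of constants $A$. The mean of $P$ on the circle is $1$, so $A^2\to1$. Hence $P\to1$ on the circle and inside it.

*Step 3: $r/\ell_0$ is bounded below.*

Suppose $r/\ell_0\to0$. Then $V$ is finite, and $z^2q$ is holomorphic on arbitrarily large disks. By Step 2 it has no zeros there. So it converges to a zero-free entire function $\psi$ with $\psi(0)=1$. By maximality of $r$, we have $\max_{\overline{\mathbb D}}|\psi-1|=1/2$.

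By Hurwitz's theorem, $y=z/\sqrt\psi$ satisfies $y'\ne1/2$ off $V$. By Miranda's theorem, the functions $y(Rz)/R$, for large $R$, form a normal family on $1/2<|z|<2$. Since $\log|\psi|$ is harmonic and vanishes at $0$, we have $|\psi|=1$ somewhere on each circle about $0$. The family is therefore bounded on $|z|=1$. Thus $1/\psi$ is bounded, so $\psi\equiv1$, a contradiction.

*Step 4: the other points of the cycle.*

For $0\le j<n$, let $h_j=f^{n-j}\circ g$, the branch of $f^{-j}$ taking $b_0$ to $b_{-j}$. Pull back the identity $q=\mathcal L^{n-j}q+\sum_{l<n-j}\mathcal L^le$ by $h_j$. This expresses $h_j^*q$ as a sum of some of the terms $h^*q$ in (3), including $g^*q$, with error at most $\mathcal E$. Hence
$$|h_j^*q-g^*q|\le|q|+\nu-|g^*q|.$$
The right side tends to $0$ in $L^1_{\rm loc}(\mathbb C\setminus V)$. So $h_j^*q/q\to1$ on $\mathbb C\setminus V$, uniformly in $j$.

By (A2), $\chi\circ h_j=h_j\circ f^n-h_j=(1+o(1))h_j'\chi$. Therefore
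$$P\circ h_j=(1+o(1))\frac{h_j^*q}{q}\,P\to1$$
on circles missing $V$, and hence inside them. By Step 3 and (A2), the images under the $h_j$ of a fixed large disk cover $\Sigma_4$. This proves Proposition 3. ∎

## 4. No iterate is close to the identity

**Proposition 4.** *There is $\eta>0$ such that $\sup_{D(z,r)}|f^n-\mathrm{id}|\ge\eta r$ for every $n\ge1$ and every disk $D(z,r)$.*

*Proof.* Put $\chi_n=f^n-\mathrm{id}$ and $S_n=\{|\chi_n'|<\theta\}$. This is a nonempty bounded open set with simply connected components. By Proposition 3, $\chi_n$ has no zeros on $\overline{S_n}$. So
$$\eta_n=\min_{z\in S_n}\frac{|\chi_n(z)|}{\operatorname{dist}(z,\partial S_n)}$$
exists and is positive. For $\eta<\theta/2$, Cauchy's estimate gives
$$|\chi_n|\le\eta r\text{ on }D(z,r)\quad\Longrightarrow\quad D(z,r/2)\subset S_n\text{ and }\eta_n\le2\eta.\tag{9}$$
It suffices to prove $\inf\eta_n>0$.

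Suppose not. Take a sequence of $n$ with $\eta_n\to0$ and $\eta_n<\eta_p$ for all $p<n$. Let $z_0$ attain the minimum, let $r_0=\operatorname{dist}(z_0,\partial S_n)$, and write $\chi=\chi_n$.

In the chart $(z_0,r_0)$, minimality gives $|\chi(0)/\chi(z)|\le1/(1-|z|)$ on $\mathbb D$. So $\chi/\chi(0)$ converges on $\mathbb D$ to a zero-free holomorphic function, and $f^n\to\mathrm{id}$ there. Hence every $f^j$ with $0\le j\le n$ is univalent on $D(z_0,3r_0/4)$. Since $f^j$ commutes with $f^n$, Koebe's theorem gives, uniformly in $j$,
$$\chi\circ f^j=(1+o(1))(f^j)'\chi,\qquad \chi'\circ f^j=o(1)\qquad\text{on }D(z_0,r_0/2).\tag{10}$$
In particular, $f^j(D(z_0,r_0/2))\subset S_n$. Put $z_j=f^j(z_0)$ and $r_j=|(f^j)'(z_0)|r_0$.

*The family $D(z_j,r_j)$, $0\le j<n$, has bounded multiplicity.* Otherwise, unboundedly many of the maps $f^j$, read in one pair of charts, lie in a fixed compact family of univalent maps. By pigeonholing there are $0\le j<j+p<n$ with $p=o(n)$ and $f^{j+p}-f^j=o(r_j)$ on $D(z_0,r_0/2)$. Applying $f^{n-j}$, which is univalent on $f^j(D(z_0,3r_0/4))$, gives $\chi_p=o(r_0)$ on $D(z_0,r_0/4)$.

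Let $\Phi$ be a primitive of $1/\chi$ on $S_n$. For $z\in D(z_0,r_0/4)$ and $z'=z+o(r_0)$, integration of (10) gives
$$\Phi(f^j(z'))-\Phi(f^j(z))=(1+o(1))\frac{z'-z}{\chi(z)}\qquad(0\le j\le n).$$
Use this, with $z'=f^p(z)$ on the left and $z'=f^n(z)$ on the right, in the identity
$$\sum_{j=0}^{n-1}\big[\Phi(f^{j+p}(z))-\Phi(f^j(z))\big]=\sum_{j=0}^{p-1}\big[\Phi(f^{j+n}(z))-\Phi(f^j(z))\big].$$
We obtain $\chi_p=(1+o(1))(p/n)\chi=o(\eta_nr_0)$ on $D(z_0,r_0/4)$. By (9), $\eta_p<\eta_n$, contrary to the choice of $n$.

We may therefore apply Lemma 1 to this family and the critical values of $f^n$. We get a chart $(z_j,r_j)$ and a limit set $V$. By (10) and the Koebe quarter theorem, $f^n\to\mathrm{id}$ on $D_{1/8}$ in this chart.

Continue the corresponding inverse branch along chains of disks in $\mathbb C\setminus V$. By Koebe's theorem and the identity theorem, every continuation tends to the identity. Distinct inverse branches on a disk have disjoint images, so continuation around a circle missing $V$ returns to the same branch. By Lemma 2, the branch extends to every $D_R$, and $f^n\to\mathrm{id}$ on $\mathbb C$.

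Thus eventually $D(z_j,3r_j)\subset S_n$. But $|\chi(z_j)|\sim\eta_nr_j$ by (10). This contradicts the definition of $\eta_n$. ∎

## 5. Blowing up the line field

Fix a Lebesgue point $x\in J$ of $\mu$, with $|\mu(x)|=1$, whose orbit avoids $0$.

Say that a holomorphic map $\phi$ *overlaps* on a disk if the disk contains distinct points $z,z'$ with
$$\phi(z)=\phi(z'),\qquad\operatorname{Re}\big(\phi'(z)\overline{\phi'(z')}\big)>0.$$
Among any five nonzero complex numbers, two make an acute angle. So a nonconstant map that does not overlap is at most $4$-valent. If $f^t$ overlaps, then so does $f^{t+1}$: move the pair slightly so that its common image is not $0$.

Define
$$\tau(\delta)=\min\{t:f^t\text{ overlaps on }D(x,\delta)\},\qquad T(\delta)=\tau(\delta)-\tau(3\delta/2).$$
The function $\tau$ is finite, because the iterates have unbounded valence near any point of $J$. It is nonincreasing, and $\tau(\delta)\to\infty$ as $\delta\to0$.

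At a given scale $\delta$, put
$$F_t(w)=\frac{f^t(x+\delta w)-f^t(x)}{r_t},$$
where $r_t>0$ is chosen so that $\max_{|w|\le1/2}|F_t|=1$. For $t\le s$ we have $F_s=H_{t,s}\circ F_t$, where $H_{t,s}$ is $f^{s-t}$ read in the corresponding charts.

A sequence of functions normalized in this way, with bounded valence on $D_B$ for some $B\ge1$, subconverges on $D_B$ to a nonconstant function. Indeed, Montel's theorem applies away from the finitely many limits of preimages of $0$ and $1$, and the maximum principle handles those points.

**Lemma 5.** *Let $\delta\to0$, and suppose that $F_s\to F$ on a domain $\Omega\supset\mathbb D$.*

**(a)** *Every conformal map $\gamma$ between subdomains of $\Omega$ with $F\circ\gamma=F$ is affine, with real derivative.*

*Suppose further that $\Omega=\mathbb C$.*

**(b)** *Either $F$ is a polynomial of degree at most $2$, or $F(w)=A+Be^{\alpha w}+Ce^{-\alpha w}$. Put $\omega(F)=\infty$ in the first case. In the second, put $\omega(F)=\pi/|\alpha|$, half the length of the shortest period.*

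**(c)** *If $R>\omega(F)$, then $F_s$ eventually overlaps on $D_R$. If $R<\omega(F)$, it eventually does not.*

**(d)** *For any times $t\le s$, along a subsequence, $F_t\to E$ and $H_{t,s}\to H$ on $\mathbb C$, with $F=H\circ E$. If $\omega(E)<\infty$, then $H$ is a polynomial and $\omega(E)=(\deg H)\,\omega(F)$.*

*Proof.* (a) Near a noncritical point, $\gamma$ is a limit of conformal maps preserving $F_s$. By (H2), these maps preserve the Beltrami coefficients $\mu(x+\delta w)$, which converge in $L^1_{\rm loc}$ to the nonzero constant $\mu(x)$. Hence $\overline{\gamma'}/\gamma'=1$, so $\gamma'$ is a real constant.

(b) Let $\Gamma$ be the group of affine maps preserving $F$. Since $F$ is nonconstant and entire, $\Gamma$ is discrete, its elements have derivative $\pm1$, and its translation subgroup has rank at most one. By (a), $\Gamma$ is transitive on the noncritical points of each fiber. So $F$ induces an injective holomorphic function on $\mathbb C/\Gamma$. In a suitable affine coordinate the quotient map is $w$, $w^2$, $e^w$ or $\cos w$. Injective holomorphic functions on $\mathbb C$ are affine, and those on $\mathbb C^*$ have the form $A+B\zeta^{\pm1}$. This gives the list.

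(c) The first assertion follows from Hurwitz's theorem. For the second, suppose overlapping pairs converge to $w,w'\in\overline{D_R}$.

If $w=w'$, this is a critical point of $F$, which is simple by (b). The ratio of the two derivatives then tends to $-1$, which is impossible. So $w\ne w'$. By (b), $F'(w)=\pm F'(w')$, and the overlap condition forces $F'(w)=F'(w')$. Since $F$ solves an autonomous second-order linear differential equation, $w'-w$ is a period. Hence $\omega(F)\le R$.

(d) On each disk the valence of $F_t$ is at most that of $F_s$, which is bounded. So $F_t$ subconverges to a nonconstant entire function $E$. The maps $H_{t,s}$ are locally bounded on $E(\mathbb C)$, which omits at most one point. By the maximum principle they are locally bounded on $\mathbb C$.

Every period of $E$ is a period of $F$. So if $\omega(E)<\infty$, then $\omega(E)=k\omega(F)$ for an integer $k\geq1$. With a suitable $\zeta=e^{\alpha w}$,
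$$H(A+B\zeta+C\zeta^{-1})=A'+B'\zeta^k+C'\zeta^{-k},\qquad B\ne0.\tag{11}$$
Letting $\zeta\to\infty$ shows that $H$ is a polynomial of degree $k$. ∎

The next proposition produces entire limits. It takes the place of a priori bounds.

**Proposition 6.** *Suppose that $\delta\to0$, and that integers $L\ge1$ and a fixed constant $C_0$ satisfy*
$$T(\delta)\ge L,\qquad T\le C_0L\ \text{ on }[3\delta/2,\infty).\tag{12}$$
*Then, along a subsequence, there are times $s$ with $\tau(3\delta/2)+\lfloor L/2\rfloor\le s<\tau(3\delta/2)+L$ such that $F_s$ converges on $\mathbb C$ to a function $F$ with $1\le\omega(F)\le3/2$.*

*Proof.* *Step 1: choice of $s$.*

Let $I$ be the stated set of times, so $|I|\ge L/2$. For $s\in I$ we have $s<\tau(\delta)$, so $F_s$ is at most $4$-valent on $\mathbb D$.

The family $\{D(f^s(x),r_s)\}_{s\in I}$ has bounded multiplicity. Otherwise, compactness and pigeonholing give $s<s'$ such that $f^s(x+\delta w)$ and $f^{s'}(x+\delta w)$, read in a common chart, converge to the same nonconstant function. Then $f^{s'-s}\to\mathrm{id}$ on a fixed disk in that chart, contrary to Proposition 4.

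For each integer $B\ge2$, let $t_B=\tau(B\delta)-1$. Summing (12) over the scales $(3/2)^j\delta$ gives $0<s-t_B\le C_BL$ for all $s\in I$, with $C_B$ fixed. So the critical values of $f^{s-t_B}$ lie in the set
$$\{f^j(0):1\le j\le C_BL\},$$
which does not depend on $s$.

Apply Lemma 1 to the counting measures of these sets, and take a diagonal subsequence. We get $s\in I$ such that $F_s$ converges on $\mathbb D$ and, for every $B$:

- $F_{t_B}$ converges on $D_B$ to a nonconstant function $E_B$;
- the critical values of $H_{t_B,s}$ accumulate in $\mathbb C$ only on a closed countable set $V_B$.

Let $\Omega$ be the component containing $\mathbb D$ of the open set where the sequence $F_s$ is locally bounded. It is simply connected by the maximum principle, and $F_s\to F$ on $\Omega$ by Vitali's theorem. We show that $\Omega=\mathbb C$. The boundary argument is in the spirit of Epstein's theory of finite type maps [Ep].

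*Step 2: inverse branches.*

Let $W_B$ be the open set where the sequence $H_{t_B,s}$ is locally bounded. If $w\in D_B$ and $E_B(w)\in W_B$, then $F_s$ is bounded near $w$. We claim:

$(*)$ If $w\in\Omega\cap D_B$ and $F(w)$ lies in a disk $D\Subset\mathbb C\setminus V_B$, then there is a univalent $G:D\to W_B$ with $G\circ F=E_B$ near $w$.

Take the branch of $H_{t_B,s}^{-1}$ on $D$ that sends $F_s(w)$ to $F_{t_B}(w)$. Its composition with $F_s$ equals $F_{t_B}$ on a fixed neighborhood of $w$. So these branches converge near $F(w)$ to a nonconstant function. By Koebe's theorem they converge on $D$ to a univalent map $G$. Each point of $G(D)$ has a neighborhood that $H_{t_B,s}$ eventually maps into $D$. This proves $(*)$.

Put $V=\bigcup_BV_B$. Suppose a path in $\Omega$ tends to a point $w_*\in\mathbb C$, and $F$ tends along it to a point $z\in\mathbb C\setminus V$. Applying $(*)$ along a tail of the path, with $B>|w_*|$, gives $E_B(w_*)=G(z)\in W_B$. Hence $w_*\in\Omega$.

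*Step 3: local symmetries are global.*

Let $\gamma$ be as in Lemma 5(a), extended as an affine map. The set $\Omega\setminus F^{-1}(V)$ is path connected. Continue the identity $F\circ\gamma=F$ along paths in it. By Step 2, the image paths never leave $\Omega$. Each remaining point of $\Omega$ is surrounded by small circles missing $F^{-1}(V)$. Since $\Omega$ is simply connected, $\gamma(\Omega)\subset\Omega$. The same holds for $\gamma^{-1}$.

These maps therefore form a group $\Gamma$ preserving $\Omega$ and $F$. All contractions in $\Gamma$ have the same fixed point. Otherwise a commutator would be a nontrivial translation, and its conjugates would give arbitrarily short periods of $F$.

*Step 4: $\Omega$ has no boundary.*

Suppose $\partial\Omega$ meets $D_B$. Call $w_*\in\partial\Omega\cap D_B$ *exceptional* if there are $w_j\to w_*$ in $\Omega$ with $F(w_j)\to z\in\mathbb C\setminus V_B$.

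Let $w_*$ be exceptional with $E_B'(w_*)\ne0$. Apply $(*)$ at $w_j$, with a fixed disk about $z$. The resulting univalent maps $G_j$ omit $E_B(w_*)$, whereas $G_j(F(w_j))\to E_B(w_*)$. By Koebe's theorems, $G_j$ tends to the constant $E_B(w_*)$.

Thus, on a smaller disk, $\widehat G_j=E_B^{-1}\circ G_j$ are inverse branches of $F$ with values in $\Omega$, and they tend to $w_*$. For a fixed large $j_0$, the maps $\widehat G_j\circ\widehat G_{j_0}^{-1}\in\Gamma$ are eventually contractions, and their fixed points tend to $w_*$. By Step 3, there is at most one such $w_*$.

The exceptional points therefore have no accumulation point in $D_B$. Since $\Omega$ is simply connected, $\partial\Omega$ has no isolated points. So there is a disk $U\subset D_B$, centered on $\partial\Omega$, with no exceptional points. After shrinking $U$, the function $F$ omits some disk $D(z_0,t)\Subset\mathbb C\setminus V_B$ on $U\cap\Omega$.

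The bounded function $\widetilde F=1/(F-z_0)$ has all its cluster values at $U\cap\partial\Omega$ in a compact countable set $\{v_l\}$. The function
$$\sum_l2^{-l}\log|\widetilde F-v_l|$$
is subharmonic on $U\cap\Omega$, is not identically $-\infty$, and tends to $-\infty$ at $U\cap\partial\Omega$. Extended by $-\infty$, it is subharmonic on $U$. So $U\setminus\Omega$ is polar. But this set contains a nondegenerate continuum, because $\widehat{\mathbb C}\setminus\Omega$ is connected. This is a contradiction.

Hence $\Omega=\mathbb C$. Finally, $F_s$ overlaps on $D_{3/2}$ and not on $\mathbb D$, so Lemma 5(c) gives $1\le\omega(F)\le3/2$. ∎

## 6. Proof of the Main Theorem

We trace the periodic limit backward through its last two passages over the critical point.

**Lemma 7.** *Let $\delta\to0$ and $t=\tau(\beta\delta)$, with $\beta$ fixed. Suppose $F_t\to F$ on $\mathbb C$ and $\omega(F)<\beta$. Then, along a subsequence, there are $a\in\mathbb C^*$ such that*
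$$f^{t-1}(x+\delta w)/a\to e^{\alpha w}+Ce^{-\alpha w},$$
*where $\pi/|\alpha|=d\,\omega(F)$, $|C|\le1$, and $C=0$ if $d\ge3$.*

*Proof.* By Lemma 5(d), $F_{t-1}\to E$ and $H_{t-1,t}\to H$. By Lemma 5(c), $\omega(E)\ge\beta>\omega(F)$, so $H$ is not affine.

Let $z_*$ be the position of $0$ in the chart at time $t-1$. Then $H_{t-1,t}''/H_{t-1,t}'=(d-1)/(z-z_*)$. As $H$ is not affine, $z_*$ has a finite limit $z_\infty$, and $H$ is an affine function of $(z-z_\infty)^d$. So $E$ is transcendental, and $\omega(E)=d\,\omega(F)$.

In (11), the coefficient of $\zeta^{d-1}$ gives $A=z_\infty$. For $d\ge3$, the coefficient of $\zeta^{d-2}$ gives $C=0$. It remains to choose the sign of $\alpha$ and rescale. ∎

Define
$$\Lambda(\delta)=\max_{|z-x|\le\delta}\big|f^{\tau(7\delta/4)-1}(z)\big|.$$
Let $N(\delta)$ be the largest $j$ such that $f^j$ is at most $d$-valent on $D(0,10\Lambda(\delta))$. It is finite because $0\in J$.

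**Proposition 8.** *Under the hypotheses of Proposition 6, along a subsequence there are scales $\delta'\ge8\delta/5$ and integers $p\to\infty$ with*
$$L/2\le N(\delta)\le p\le\min\{N(\delta'),T(\delta')\}.$$

*Proof.* Take $s$ and $F$ from Proposition 6. Put $\omega=\omega(F)\in[1,3/2]$ and $\omega_1=d\omega$. All the functions $F_t$ below are taken at the scale $\delta$.

*The two passages.* Let $t_1=\tau(7\delta/4)\le s$. By Lemma 5(c,d), the half-period of $\lim F_{t_1}$ is a multiple of $\omega$ and is at most $7/4$. So it equals $\omega$. By Lemma 7, $\lim F_{t_1-1}$ has half-period $\omega_1$.

Put $\delta'=\frac45\omega_1\delta$ and $t_2=\tau(7\delta'/4)=\tau(\frac75\omega_1\delta)$. By Lemma 5(c), $t_2\le t_1-1$. The half-period of $\lim F_{t_2}$ is a multiple of $\omega_1$ and is at most $\frac75\omega_1$, so it equals $\omega_1$. Lemma 5(c) now gives $\tau(3\delta'/2)\le t_2$ and $\tau(\delta')\ge t_1$. Therefore
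$$p:=t_1-t_2\le T(\delta').$$

Apply Lemma 7 at $t_1$ and $t_2$. It gives numbers $a_1,a_2$ and limits
$$\phi_j=\lim f^{t_j-1}(x+\delta w)/a_j\quad(j=1,2),\qquad \phi_2=e^{\alpha w}+Ce^{-\alpha w}.$$
By Lemma 5(d), $f^p(a_2z)/a_1$ converges to a polynomial of degree $d$ taking $\phi_2$ to $\phi_1$. This polynomial is a function of $z^d$, and $\phi_1$ has no constant Fourier term. Recall that $C=0$ unless $d=2$. After multiplying $a_1$ by a constant, we obtain
$$f^p(a_2z)/a_1\to z^d-2C,\qquad \phi_1=e^{d\alpha w}+C^2e^{-d\alpha w}.\tag{13}$$

*Comparison of sizes.* Eventually
$$|a_2|\le4|a_1|.\tag{14}$$
Otherwise, by (13), $f^p$ maps $D(0,|a_2|)$ compactly into itself, which gives an attracting cycle.

Also $\max_{\overline{\mathbb D}}|\phi_1|\ge1$. This is clear if $C=0$. If $d=2$, then $|2\alpha|=\pi/\omega_1>1$, and Cauchy's estimate bounds the maximum below by $\max(|1+C^2|,|1-C^2|)\ge1$. Consequently
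$$(1-o(1))|a_1|\le\Lambda(\delta)=O(|a_1|),\qquad\Lambda(\delta')=O(|a_2|).\tag{15}$$

*The inequalities for $N$.* By (13) and (15), $f^p$ is at most $d$-valent on $D(0,10\Lambda(\delta'))$. Thus $N(\delta')\ge p$.

By (13)–(15), $f^p$ has $d$ zeros in $D(0,2|a_2|)\subset D(0,10\Lambda(\delta))$. So $f^{p+1}$ takes the value $c$ at least $d^2$ times there, and $N(\delta)\le p$.

By Lemma 5(d), the maps $f^{s-t_1+1}(a_1z)$, read in the chart at time $s$, converge to a polynomial of degree $d$. By (15), $N(\delta)\ge s-t_1+1\ge L/2$.

*Divergence of $p$.* The point $x$ is a density point of the invariant set $J\subset\overline{D_2}$, and $\phi_2$ is unbounded. Hence $a_2\to0$. If $p$ were constant along a subsequence, (13) would give
$$a_1\sim f^p(a_2)-f^p(0)=O(|a_2|^d),$$
contrary to (14). ∎

**End of the proof.** Suppose first that $T$ is bounded. Since $\tau(\delta)\to\infty$, there are scales $\delta\to0$ with $T(\delta)\ge1$. Proposition 8 with $L=1$ gives $T(\delta')\to\infty$, a contradiction.

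So $T$ is unbounded. Since $T\le\tau$ and $\tau$ is nonincreasing,
$$\sup\{\delta:T(\delta)\ge K\}\to0\quad\text{as }K\to\infty.$$
For each large integer $K$, choose $\delta_K$ in the set $\{T\ge2K\}$, larger than two thirds of its supremum. Then $T<2K$ on $[3\delta_K/2,\infty)$. Proposition 8 with $L=2K$ shows that $N(\delta_K)\ge K$ for infinitely many $K$.

For these $K$, the set
$$\mathcal A_K=\{\delta\ge\delta_K:\ T(\delta)\ge K,\ N(\delta)\ge K\}$$
is nonempty, and $\sup\mathcal A_K\to0$. Choose $\hat\delta_K\in\mathcal A_K$ with $\hat\delta_K>\frac23\sup\mathcal A_K$. These scales satisfy (12) with $L=K$ and $C_0=2$.

For some large $K$, Proposition 8 gives $\delta'\ge\frac85\hat\delta_K$ with
$$\min\{N(\delta'),T(\delta')\}\ge N(\hat\delta_K)\ge K.$$
Then $\delta'\in\mathcal A_K$ and $\delta'>\sup\mathcal A_K$, which is absurd. So (H1) and (H2) cannot both hold, and the Main Theorem is proved. ∎
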